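\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\cH{{\mathcal H}}
\def\le{\leqslant}
\def\ge{\geqslant}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Low}{Low}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{sublem}[lemma]{Sublemma}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{question}[lemma]{Question}

\begin{document}

\title[How to read positivity and length in an Artin group]
{How to read positivity and length\\ in an arbitrary Artin group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that an element of an arbitrary Artin group is positive if and only
if its categorical curve diagram carries no negative label, and that the
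extreme labels give the Garside length of every fraction of positive elements.
\end{abstract}
\maketitle

\section{Introduction}

Does one need a Garside element in order to read a length from a diagram?
Wiest~\cite{W} labelled the curve diagram of a braid~$\beta$ by winding
numbers, and showed that the largest label $LL(\beta)$ and the smallest label
$SL(\beta)$ are the Garside supremum and infimum. Thus $\beta$ is positive
exactly when $SL(\beta)\ge0$, and its Garside length is
\begin{equation}\label{E:formula}
\max(LL(\beta),0)-\min(SL(\beta),0).
\end{equation}
His proof makes $\beta$ positive by multiplying it with a power of the half
twist, which has no counterpart outside spherical type. Nevertheless, we shall
prove that in \emph{every} Artin group the positivity criterion holds for all
elements, and that \eqref{E:formula} is the length of every fraction of
positive elements (Theorem~\ref{T:main}). In spherical type all elements are
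fractions. As a consequence, all Artin groups are quasi-lattice ordered. This
was known for spherical and right-angled groups, and is listed as open
in~\cite{LacaLi}; see also~\cite{CL}.

It is tempting to expect \eqref{E:formula} to hold without any hypothesis
on~$\beta$. It does not: a free group contains arbitrarily long elements all of
whose labels lie in $\{-1,0,1\}$ (Example~\ref{X:free}). For arbitrary elements
we show that the largest label is still an exact word length, for a larger
generating set (Theorem~\ref{T:all}).

Wiest's theorem has been carried over to the dual Garside structure by Ito and
Wiest~\cite{IW}, and to type~$B$ by Ito~\cite{Ito}. With complexes in place of
curves, as in~\cite{KS}, Licata and Queffelec~\cite{LQ} proved the positivity
criterion and the length formula in types $ADE$, building on Brav and
Thomas~\cite{BT}. In arbitrary type, Jensen~\cite{J} recovered the normal form
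of an element which is \emph{already known} to be positive. The recent
preprints \cite{O1,O2} prove the $K(\pi,1)$ conjecture, and show that a framed
version of the categorical action detects parabolic subgroups, so that it is
faithful and solves the word problem. The new task here is to detect the
positive monoid.

Our method owes much to \cite{O1,O2}. The harmonic heights on spherical cosets,
the use of convex hulls of dimension vectors, and the strategy of lowering paths
in Section~\ref{S:lower} appear there. We use no frame and only one layer at
a time, and we deal with ties by Sublemma~\ref{S:tie} instead of their
null-layer obstruction. None of their main theorems is assumed.

We now fix notation. Let $(m_{ij})$ be a Coxeter matrix on a finite nonempty
set~$I$, let $W=\langle s_i\rangle$ be its Coxeter group, and let
$A=\langle\sigma_i\rangle$ be its Artin group. The submonoid of~$A$ generated by
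the $\sigma_i$ is~$A^+$, and $\beta\preccurlyeq\beta'$ means
$\beta^{-1}\beta'\in A^+$. A \emph{fraction} is an element $uv^{-1}$ or
$u^{-1}v$ with $u,v\in A^+$. Reduced words lift each $w\in W$ to an element
of~$A^+$, called a \emph{Garside generator} and again written~$w$. In~$A$, the
symbol $w^{-1}$ always means the inverse of this lift. The \emph{Garside length}
$\ell(\beta)$ is the word length with respect to the Garside generators and
their inverses.

For $T\subseteq I$ we define $W_T$, $A_T$, $A_T^+$ by using only the generators
indexed by~$T$. We call $T$ \emph{spherical} if $W_T$ is finite. In that case
$\Delta_T$ denotes the longest element, and every element of $A_T$ is of the
form $uv^{-1}$ with $u,v\in A_T^+$ \cite{BS,De}.

The group $W$ acts on $V=\bigoplus_i\R\alpha_i$, preserving the form
$(\alpha_i,\alpha_j)=-2\cos(\pi/m_{ij})$. We use the standard facts about this
action~\cite{Hu}. In particular $w\alpha_i$ is positive if and only if $ws_i>w$,
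and $T$ is spherical if and only if the form is positive definite on
$V_T=\bigoplus_{i\in T}\R\alpha_i$. In that case the vectors $\varpi_j\in V_T$
defined by $(\varpi_j,\alpha_i)=\delta_{ij}$ for $i,j\in T$ have nonnegative
coordinates. We write $|x|$ for the sum of the coordinates of $x\in V$.

\section{Labellings and the main result}\label{S:main}

Khovanov and Seidel~\cite{KS} encode a curve in the punctured disk as a complex
over a zigzag algebra, whose degrees record winding numbers. Such complexes
exist for every Coxeter matrix, and they will be our curve diagrams. We use the
construction of Heng and Licata~\cite{HL}; a variant is worked out
in~\cite[Section~2]{O2}.

It starts from a fusion category~$\cC$ and objects $\Pi_{ij}$, for $i\ne j$, of
Frobenius--Perron dimension $\dim\Pi_{ij}=2\cos(\pi/m_{ij})$. If all $m_{ij}$
lie in $\{2,3,\infty\}$, one may take $\cC$ to be the category of vector spaces.
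The result is a $\C$-linear triangulated category~$\cD$, generated by objects
$P_i(c)$ with $i\in I$ and $c\in\cC$, which has the following properties. We
write $\Hom^k(X,Y)=\Hom(X,Y[k])$.
\begin{enumerate}[(F1)]
\item The space $\Hom^k(P_i(c),P_j(c'))$ is $\Hom_\cC(c,c')$ if $i=j$ and
$k\in\{0,2\}$. It is $\Hom_\cC(c,\Pi_{ij}\otimes c')$ if $i\neq j$ and $k=1$,
and it is zero otherwise. The $P_i(c)$ with $c$ simple are the simple objects
of the heart $\cH$ of a bounded $t$-structure, and objects of $\cH$ have finite
length. We say that $P_i(c)$ has \emph{colour}~$i$.
\item $\Hom^k(X,Y)$ is dual to $\Hom^{2-k}(Y,X)$.
\item $A$ acts on $\cD$, on the left, by exact equivalences, and there are exact
triangles
\[
\bigoplus_S\Hom^*(S,X)\otimes S\to X\to\sigma_iX,\qquad
\sigma_i^{-1}X\to X\to\bigoplus_S\Hom^*(X,S)^\vee\otimes S .
\]
Here $S$ runs over the simple objects of colour~$i$, and the maps involving~$S$
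are evaluation and coevaluation.
\item Each $e\in\cC$ gives an exact functor $-\otimes e$ which sends $P_i(c)$ to
$P_i(c\otimes e)$ and commutes with the action of~$A$.
\end{enumerate}
Reversing all arrows and replacing each $\sigma_i$ by $\sigma_i^{-1}$ preserves
these properties. So every statement below has a \emph{mirror image}.

We call the cohomology object $H^k(X)\in\cH$ the \emph{$k$th layer} of~$X$. We
write $\cD^{\le k}$, $\cD^{\ge k}$, $\cD^{[k,l]}$ for the objects whose nonzero
layers lie in the indicated range. An object of~$\cH$ is \emph{$T$-supported} if
all its composition factors have colours in~$T$. It has an \emph{$i$-top}, or an
\emph{$i$-socle}, if it has a simple quotient, or a simple subobject, of
colour~$i$. Setting $[P_i(c)]=\dim(c)\,\alpha_i$ defines an additive class
$[X]\in V$. By (F1) and Frobenius reciprocity,
\begin{equation}\label{E:euler}
(\alpha_i,[X])=\sum_{c\text{ simple}}\dim(c)\sum_k(-1)^k
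\dim_\C\Hom^k(P_i(c),X).
\end{equation}
Hence $[\sigma_iX]=s_i[X]$.

Let $G$ be the direct sum of all simple objects of~$\cH$; it plays the part of
the trivial curve diagram. The \emph{diagram} of $\beta\in A$ is
$D_\beta=\beta G$. Its \emph{labels} are the integers $k$ with
$H^k(D_\beta)\ne0$, and $LL(\beta)$ and $SL(\beta)$ are the largest and the
smallest of them. We have $LL(\beta)\le k$ if and only if
$\beta\cD^{\le0}\subseteq\cD^{\le k}$, and similarly for $SL$. Therefore
\[
LL(\beta\beta')\le LL(\beta)+LL(\beta'),\qquad SL(\beta)=-LL(\beta^{-1}).
\]

\begin{theorem}\label{T:main}
Let $A$ be any Artin group of finite rank, and let $\beta\in A$.
\begin{enumerate}[\rm(a)]
\item The element $\beta$ lies in $A^+$ if and only if $SL(\beta)\ge0$.
\item We have $\ell(\beta)\ge\max(LL(\beta),0)-\min(SL(\beta),0)$, and equality
holds whenever $\beta$ is a fraction.
\end{enumerate}
\end{theorem}

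The heart of the matter is the following lemma, whose proof occupies
Section~\ref{S:lower}. A \emph{multidiagram} is a nonzero finite direct sum of
shifted diagrams $D_\gamma[n]$.

\begin{lemma}\label{L:conn}
Let $X$ be a multidiagram. Any two elements of
$\{g\in A: gX\in\cD^{\le0}\}$ are joined within this set by a sequence of left
multiplications by letters~$\sigma_i^{\pm1}$.
\end{lemma}

To deduce the theorem from it, we need to know how letters and Garside
generators move the layers.

\begin{lemma}\label{L:letter}
\begin{enumerate}[\rm(a)]
\item If $S$ is simple of colour~$i$, then $\sigma_iS=S[-1]$. The letters
$\sigma_i^{\pm1}$ do not change the multiplicity, in any layer, of a simple
object of another colour. The letter $\sigma_i$ preserves $\cD^{\ge k}$, and
$\sigma_i^{-1}$ preserves $\cD^{\le k}$.
\item For $X\in\cD^{\le k}$, we have $\sigma_iX\in\cD^{\le k}$ if and only if
$H^k(X)$ has no $i$-top. For $X\in\cD^{\ge k}$, we have
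$\sigma_i^{-1}X\in\cD^{\ge k}$ if and only if $H^k(X)$ has no $i$-socle.
\item If $M\in\cH$ has neither an $i$-top nor an $i$-socle, then
$(\alpha_i,[M])\le0$. In case of equality, $\sigma_i^{-1}M\cong M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use the long exact sequences of the triangles in (F3). For (a), note that if
$X\in\cD^{\ge k}$ then $\bigoplus_S\Hom^k(S,X)\otimes S\to H^k(X)$ is injective.
For (b), if $X\in\cD^{\le k}$ then (F2) shows that $\Hom^l(S,X)$ vanishes for
$l>k+2$, and is dual to $\Hom(H^k(X),S)$ for $l=k+2$. In (c) only the terms with
$k=1$ survive in~\eqref{E:euler}. If they vanish too, then $\Hom^*(M,S)=0$ for
all $S$ of colour~$i$.
\end{proof}

We recall a basic fact about tilting (cf.~\cite{HRS}). If $\cH'$ is the heart of
a bounded $t$-structure and $\cH'\subseteq\cD^{[0,1]}$, then every $M\in\cH$ fits
into an exact sequence
\begin{equation}\label{E:tilt}
0\to K\to M\to Q\to0\quad\text{in }\cH,\qquad K\in\cH'[1],\quad Q\in\cH'.
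\end{equation}
Indeed, by orthogonality the cohomology of $M$ for the new $t$-structure lies in
degrees $-1$ and~$0$, and the long exact sequence puts both pieces in~$\cH$. In
particular, a simple object of~$\cH$ lies in $\cH'$ or in $\cH'[1]$.

\begin{lemma}\label{L:gen}
Let $w$ be a Garside generator, and let $S$ be simple of colour~$i$.
\begin{enumerate}[\rm(a)]
\item We have $w\cH\subseteq\cD^{[0,1]}$ and $w^{-1}\cH\subseteq\cD^{[-1,0]}$.
The object $wS$ lies in $\cH$ if $ws_i>w$, and in $\cH[-1]$ otherwise.
\item If $Z\in\cD^{\le k}$ and $H^k(w^{-1}Z)$ has an $i$-top, then $ws_i>w$.
If $Z\in\cD^{\ge k}$ and $H^k(wZ)$ has an $i$-socle, then $s_iw>w$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Suppose $w\cH\subseteq\cD^{[0,1]}$. Then $w^{-1}\cH\subseteq\cD^{[-1,0]}$, so
\eqref{E:tilt} with $\cH'=w^{-1}\cH[-1]$ puts $wS$ in $\cH$ or in $\cH[-1]$. The
sign of $w\alpha_i$ decides which. If $ws_i>w$, then
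$w\sigma_iS=wS[-1]\in\cH[-1]$, while $\sigma_i$ sends the simple objects of other
colours into~$\cH$ by Lemma~\ref{L:letter}. So
$w\sigma_i\cH\subseteq\cD^{[0,1]}$, and we conclude by induction on~$w$.

(b) If $w=w'\sigma_i$ with $w'$ positive, then
$\sigma_iw^{-1}Z=w'^{-1}Z\in\cD^{\le k}$, and Lemma~\ref{L:letter}(b) excludes
an $i$-top. The second statement is the mirror image of the first.
\end{proof}

We shall often take $\cH'=w\cH$ in \eqref{E:tilt}. Then
\begin{equation}\label{E:KQ}
K=wH^{-1}(w^{-1}M)[1],\qquad Q=wH^0(w^{-1}M).
\end{equation}
If $w\in W_T$, then $K$ is $T$-supported, by Lemma~\ref{L:letter}(a).

The next lemma is a version of the divisibility test of \cite{BT,J}.

\begin{lemma}\label{L:test}
Let $u\in A^+$, and let $S$ be simple of colour~$i$. If $uS\in\cD^{\ge1}$, then
$u\in A^+\sigma_i$. If $u^{-1}S\in\cD^{\le-1}$, then $u\in\sigma_iA^+$.
\end{lemma}

\begin{proof}
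We prove the first statement by induction on the number of letters of~$u$; the
second is its mirror image. Clearly $u\ne1$. Write $u=u'w$ with $u'\in A^+$ and
$w$ a Garside generator which is as long as possible. If $ws_i<w$ we are done.
Otherwise $wS\in\cH$. Let $S'\subseteq wS$ be a simple subobject, of colour~$j$
say. As $u'$ preserves $\cD^{\ge0}$, the layer $H^0(u'S')$ embeds in
$H^0(uS)=0$. By induction $u'\in A^+\sigma_j$. But $s_jw>w$ by
Lemma~\ref{L:gen}(b), which contradicts the choice of~$w$.
\end{proof}

We can now relax a diagram from the top, in the spirit of~\cite{W}, provided
that a positive upper bound forces the process to stop.

\begin{lemma}\label{L:relax}
Suppose that the set $\mathcal U=\{p\in A^+:\beta\preccurlyeq p\}$ is nonempty.
Then there is a product $u$ of at most $\max(LL(\beta),0)$ Garside generators
such that $LL(u^{-1}\beta)\le0$ and $u\preccurlyeq p$ for all $p\in\mathcal U$.
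If $\beta\in A_T$, these generators lie in~$W_T$. If $\beta\in A^+$, then
$u=\beta$.
\end{lemma}

\begin{proof}
Suppose $k=LL(\beta)\ge1$, and choose a simple quotient $S$ of $H^k(D_\beta)$, of
colour~$i$ say. There is a triangle $Y\to D_\beta\to S[-k]$ with
$Y\in\cD^{\le k}$. For $p\in\mathcal U$ we have $p^{-1}D_\beta\in\cD^{\le0}$ and
$p^{-1}Y\in\cD^{\le k}$. So both ends of the exact sequence
\[
H^k(p^{-1}D_\beta)\to H^0(p^{-1}S)\to H^{k+1}(p^{-1}Y)
\]
vanish, and $\sigma_i\preccurlyeq p$ by Lemma~\ref{L:test}. Replace $\beta$ by
$\sigma_i^{-1}\beta$, replace each $p$ by $\sigma_i^{-1}p$, and repeat as long as
the largest label is positive.

The product $u$ of the removed letters satisfies $u\preccurlyeq p$ for every
original~$p$, so the process stops. The largest label never increases. By
Lemma~\ref{L:gen}(b), the letters removed while it keeps a given value form a
reduced word. If $\beta\in A_T$, all layers of positive degree are
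$T$-supported, so only letters from $T$ occur.

Finally, if $\beta\in A^+$ then $\beta\in\mathcal U$, so $u^{-1}\beta$ is positive
and has no positive label. It must be trivial, because a positive element ending
in $\sigma_i$ sends the simple objects of colour $i$ into $\cD^{\ge1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}, assuming Lemma~\ref{L:conn}]
(a) Positive elements satisfy $SL\ge0$ by Lemma~\ref{L:letter}. Conversely, let
$SL(\beta)\ge0$. By Lemma~\ref{L:conn} with $X=G$, there is a path from $1$ to
$\beta^{-1}$ along which $LL\le0$. We claim that every element of this path is
the inverse of a positive element. A step from $u^{-1}$ to
$\sigma_i^{-1}u^{-1}$ clearly preserves this property. Consider a step from
$u^{-1}$ to $\sigma_iu^{-1}$. Then $SL(u\sigma_i^{-1})\ge0$, so for $S$ of colour
$i$ we get $uS[1]=u\sigma_i^{-1}S\in\cD^{\ge0}$. By Lemma~\ref{L:test},
$u\sigma_i^{-1}$ is positive. This proves the claim, and hence~(a).

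(b) By Lemma~\ref{L:gen}(a) and subadditivity, any expression for $\beta$
contains at least $LL(\beta)$ Garside generators and at least $-SL(\beta)$
inverses of Garside generators. This gives the inequality.

Now let $\beta\in A^+(A^+)^{-1}$. Then Lemma~\ref{L:relax} applies, and by (a)
the element $v=\beta^{-1}u$ is positive. So $u$ is the least common upper bound
of $1$ and~$\beta$. Multiplying on the left by $\beta^{-1}$, we see that $v$ is
the least common upper bound of $\beta^{-1}$ and~$1$. Hence $v$ is the element
which Lemma~\ref{L:relax} associates with $\beta^{-1}$, and it is a product of
at most $\max(LL(\beta^{-1}),0)=-\min(SL(\beta),0)$ Garside generators. Since
$\beta=uv^{-1}$, equality holds. The case $\beta\in(A^+)^{-1}A^+$ is the mirror
image.
\end{proof}

\begin{cor}
Every Artin group of finite rank is quasi-lattice ordered by its positive
monoid: two elements with a common upper bound have a least one.
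\end{cor}

\begin{proof}
Translate one of the two elements to~$1$, and use the proof of~(b).
\end{proof}

Part (a) also shows that only the identity has $0$ as its only label, so that
the action on $\cD$ is faithful. In spherical type, Lemma~\ref{L:gen} gives
$\Delta_I\cH=\cH[-1]$. Then (a) says that $SL=\inf$ and $LL=\sup$, which is the
form the theorem has in~\cite{W}.

\section{Lowering paths of cosets}\label{S:lower}

In this section we prove Lemma~\ref{L:conn}. Fix a multidiagram~$X$, and put
\[
R_b=\{g\in A: gX\in\cD^{\le b}\}.
\]
This set is stable under left multiplication by the $\sigma_i^{-1}$.

A \emph{cell of type $T$} is a coset $C=A_Tg$, with $T$ spherical; the type is
part of the data. A cell $C'$ of type $U$ is a \emph{subcell} of~$C$, and $C$ is a
\emph{supercell} of~$C'$, if $U\subsetneq T$ and $C'\subseteq C$. We then call the
two cells \emph{adjacent}. Any two cells are joined by a path of adjacent cells,
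since $g$ and $\sigma_ig$ lie in a common cell of type~$\{i\}$.

\begin{sublem}\label{S:summit}
If a cell $C$ of type $T$ meets $R_b$, there is an element $q$ such that
$C\cap R_b=(A_T^+)^{-1}q$. It is the only $g\in C\cap R_b$ for which $H^b(gX)$ has
an $i$-top for every $i\in T$.
\end{sublem}

\begin{proof}
Consider the moves $g\to\sigma_ig$, with $i\in T$, inside $C\cap R_b$. If
$D_\gamma[n]$ is a summand of $X$ and $ug\in R_b$, then
$LL(u)\le b+n+LL((g\gamma)^{-1})$. By Lemma~\ref{L:relax}, only finitely many
$u\in A_T^+$ satisfy this. So every sequence of moves terminates.

Suppose that the moves $\sigma_i$ and $\sigma_j$ are both possible at~$g$. Then
$M=H^b(gX)$ has no nonzero $\{i,j\}$-supported quotient. For $w\in W_{\{i,j\}}$,
the mirror image of \eqref{E:KQ} exhibits $w^{-1}H^1(wM)[-1]$ as such a quotient.
Thus $H^{b+1}(wgX)=H^1(wM)=0$, and $wg\in R_b$. So both moves can be continued to
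$\Delta_{\{i,j\}}g$.

By Newman's diamond lemma, each element leads to a unique terminal element. As
elements of $A_T$ are fractions, any two elements of $C\cap R_b$ can be reached
by moves from a common one. Hence there is just one terminal element~$q$.
Lemma~\ref{L:letter}(b) gives its description.
\end{proof}

The \emph{level} of a cell $C$ of type $T$ is the least $b\ge0$ such that $C$
meets~$R_b$. The corresponding element $q$ is the \emph{summit} of~$C$. Suppose
that $b\ge1$, and write $M(g)=H^b(gX)$ for $g\in R_b$. The coordinates of
$[M(g)]$ outside~$T$ do not depend on $g\in C\cap R_b$. They are not all zero,
for otherwise $\Delta_T^{-1}g$ would lie in $R_{b-1}$, by Lemma~\ref{L:gen}. Let
$d\in V_{I\setminus T}$ be the vector with these coordinates, and put
\[
h=h(C)=d-\sum_{j\in T}(d,\alpha_j)\varpi_j .
\]
This is the unique vector which agrees with $[M(g)]$ outside $T$ and is
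orthogonal to~$V_T$. Its coordinates are nonnegative.

The \emph{height} of $C$ is the pair $(b,|h|)$; cells of level $0$ have height
$(0,0)$. We order heights lexicographically. For each~$T$, the number $|h|$ is a
fixed positive combination of multiplicities of simple objects, so the set of
heights is well ordered. Let $\Low(C)$ be the set of cells which are adjacent
to~$C$ and strictly lower than~$C$.

\begin{sublem}\label{S:low}
Let $C$ be a cell of positive level.
\begin{enumerate}[\rm(a)]
\item Any two cells of $\Low(C)$ are joined by a path of cells lower than~$C$.
\item If $C'$ is adjacent to $C$ and has the same height, then $\Low(C)$ and
$\Low(C')$ are either both empty or have a cell in common.
\end{enumerate}
\end{sublem}

\begin{proof}[Proof of Lemma~\ref{L:conn}, assuming Sublemma~\ref{S:low}]
Let $C_0$ be a cell of level~$0$ and let $C$ be any cell. Join them by a path
whose largest height $r$ is as small as possible, and suppose $r\neq(0,0)$.
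Consider a maximal run $C_k,\dots,C_l$ of cells of height~$r$ in the path. We have
$C_{k-1}\in\Low(C_k)$. By (b), the sets $\Low(C_k),\dots,\Low(C_l)$ are nonempty,
and consecutive ones intersect. By (a), the cell $C_{k-1}$ is therefore joined to
every cell of $\Low(C_l)$ by a path of height less than~$r$. So the run can be
bypassed, unless it ends at~$C$. By the choice of~$r$, some run does end at~$C$.
We conclude:
\begin{equation}\label{E:descent}
\text{if $R_0\ne\emptyset$, then $\Low(C)\neq\emptyset$ for every cell $C$ of
positive level.}
\end{equation}
We also conclude that any two cells of level $0$ are joined through cells of
level~$0$. Each of these meets $R_0$ in a connected set, by
Sublemma~\ref{S:summit}, and for adjacent cells these sets are nested. Hence
$R_0$ is connected.
\end{proof}

To prove Sublemma~\ref{S:low} we must compare the heights of adjacent cells. Let
$C'$, of type~$U$ and level $b\ge1$, be a subcell of~$C$, of type~$T$. Put
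$h'=h(C')$. Put $h=h(C)$ if $C$ has level~$b$, and $h=0$ if its level is smaller.
Then $h'-h$ lies in $V_T$ and is orthogonal to~$V_U$, and we have
\begin{equation}\label{E:compare}
|h'|-|h|=\sum_{j\in T\setminus U}(h',\alpha_j)\,|\varpi_j|
=\sum_{j\in T\setminus U}c_j\,(h'-h)_j ,
\end{equation}
where the $\varpi_j$ are taken in $V_T$, and the constants $c_j>0$ depend only on
$U$ and~$T$. The first equality holds because
$h'-h=\sum_j(h',\alpha_j)\varpi_j$. For the second, let $\rho_T\in V_T$ and
$\rho_U\in V_U$ be the sums of the vectors $\varpi_j$ for $T$ and for~$U$. Then
$|h'|-|h|=(\rho_T-\rho_U,h'-h)$, and
$\rho_T-\rho_U=\sum_{j\in T\setminus U}c_j\varpi_j$ with
$c_j=1-(\rho_U,\alpha_j)\ge1$.

This will be enough for supercells. For subcells we need a convexity argument.
Until the end of the proof of Sublemma~\ref{S:tie}, let $C$ be a cell of type~$T$
and level $b\ge1$, with summit~$q$ and $h=h(C)$. A lower subcell of $C$
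necessarily has level~$b$. For $u\in A^+$ and $g\in R_b$ we have
\[
M(u^{-1}g)=H^0(u^{-1}M(g)),
\]
and the functor $H^0(u^{-1}-)$ is right exact on~$\cH$. So by \eqref{E:KQ}, for
$w\in W_T$ the object $Q_w=wM(w^{-1}q)$ is a quotient of $M(q)$ with
$T$-supported kernel. Define a convex function on $V_T$ by
\[
f(\theta)=\max_{w\in W_T}\,(\theta,[Q_w]-h).
\]
It depends only on $T$ and on the object $M(q)$. By separation, $f\ge0$ if and
only if $h$ is a convex combination of the~$[Q_w]$.

On the chamber spanned by the vectors $w\varpi_j$, the maximum is attained
at~$w$. Indeed, for $v\in W_T$ the layer $H^0(w^{-1}Q_v)$ is a quotient of
$M(w^{-1}q)$, and $w^{-1}Q_v\in\cD^{[-1,0]}$. So the vector
$w^{-1}([Q_w]-[Q_v])\in V_T$ has nonnegative coordinates. In particular $f$ is
linear on each chamber, and since $w$ fixes~$h$,
\begin{equation}\label{E:ray}
f(w\varpi_j)=([M(w^{-1}q)]-h)_j .
\end{equation}
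To the face of the Coxeter fan spanned by the $w\varpi_j$ with
$j\in T\setminus U$, where $U\subsetneq T$, we attach the subcell $A_Uw^{-1}q$.
This subcell depends only on the face, and incident faces give adjacent cells.
These subcells form the \emph{apartment} of~$C$. By \eqref{E:compare} and
\eqref{E:ray}, the subcell $A_Uw^{-1}q$ is lower than $C$ if and only if
$\sum_{j\in T\setminus U}c_jf(w\varpi_j)<0$.

The next sublemma locates an arbitrary subcell relative to the apartment.

\begin{sublem}\label{S:key}
Let $C'$ be a subcell of $C$ of type $U$ and level~$b$, with summit~$g$. Write
$q=ug$ with $u\in A_T^+$, and put $Q'_y=yM(y^{-1}g)$ for $y\in W_U$. If $u$ is not
a Garside generator, then there is a positive root $\gamma\in V_T\setminus V_U$
such that
\[
(\gamma,[Q'_y])\ge0\qquad\text{for all }y\in W_U .
\]
If moreover $(\gamma,[M(g)])=0$, then $M(g)\cong M(u'^{-1}q)$ for some
$u'\in A_T^+$ with fewer letters than~$u$.
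\end{sublem}

\begin{proof}
Take a positive word for $u$ and its longest reduced suffix. This gives
$u=u''\sigma_iw$ with $w\in W_T$ and $s_iw<w$; write $w=\sigma_iw'$ with $w'$
positive. Both $g^+=wg$ and $\sigma_ig^+$ lie in~$R_b$, so $M(g^+)$ has no
$i$-top. Since $\sigma_jg\notin R_b$ for $j\in U$, we have $ws_j>w$ for $j\in U$.
Thus $w$ is the shortest element of $wW_U$. It follows that $wy$ is a Garside
generator for all $y\in W_U$, and that the positive root
$\gamma=-w^{-1}\alpha_i$ does not lie in~$V_U$.

The object $wQ'_y=wy\,M((wy)^{-1}g^+)$ is a quotient of $M(g^+)$ by
\eqref{E:KQ}, so it has no $i$-top. It has no $i$-socle by Lemma~\ref{L:gen}(b).
Lemma~\ref{L:letter}(c) now gives $(\gamma,[Q'_y])=-(\alpha_i,[wQ'_y])\ge0$.

If equality holds for $y=1$, the same lemma gives $wM(g)\cong w'M(g)$. By (F3),
the natural map $M(\sigma_i^{-1}g^+)\to M(g^+)$ has $\{i\}$-supported cokernel,
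so it is onto. We thus have surjections
\[
M(w'g)=M(\sigma_i^{-1}g^+)\to M(g^+)\to wM(g)\cong w'M(g).
\]
Applying $H^0(w'^{-1}-)$ gives surjections $M(g)\to M(w'^{-1}g^+)\to M(g)$. As
$M(g)$ has finite length, they are isomorphisms. Finally
$q=u''w\cdot w'^{-1}g^+$, so we may take $u'=u''w$.
\end{proof}

\begin{sublem}\label{S:apt}
If $C$ has a lower subcell, then it has one in its apartment; this happens if
and only if $f$ takes a negative value. Any two lower subcells of $C$ are joined
by a path of lower subcells.
\end{sublem}

\begin{proof}
We begin inside the apartment. If $f$ takes a negative value on a face~$F$, let
$F^-$ be the face spanned by those rays of $F$ on which $f<0$. The cell of $F^-$
is lower than~$C$, and $F_1\subseteq F_2$ implies $F_1^-\subseteq F_2^-$. Every
lower cell of the apartment comes from such a face~$F$. Since $\{f<0\}$ is
convex, two such faces are joined by a segment on which $f<0$. This segment runs
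through a finite sequence of successively incident faces. Replacing each $F$ in
the sequence by $F^-$, we see that the lower cells of the apartment are joined
by paths of lower subcells.

It remains to join an arbitrary lower subcell to the apartment. Among the cells
which can be reached from it through lower subcells of~$C$, choose $C'$ of least
height, and subject to this of maximal type~$U$. Put $h'=h(C')$. Then
$(h',\alpha_j)<0$ for all $j\in T\setminus U$. Otherwise, by \eqref{E:compare},
the supercell of $C'$ of type $U\cup\{j\}$ would be no higher than~$C'$, contrary
to our choice. Moreover $C'$ has no lower subcell. By the previous paragraph
applied to~$C'$, its function $f'$ is nonnegative, so $h'$ is a convex
combination of the~$[Q'_y]$.

If the element $u$ of Sublemma~\ref{S:key} were not a Garside generator, we
would get $(\gamma,h')\ge0$. But $(\gamma,h')<0$, because $\gamma$ is a positive
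root in $V_T\setminus V_U$. So $u\in W_T$, and $C'=A_Uu^{-1}q$ lies in the
apartment.
\end{proof}

\begin{sublem}\label{S:tie}
Suppose that $C$ has a subcell $C'$ of level $b$ such that $h(C')=h$ and $C'$ has
no lower subcell. Then $C$ has no lower subcell.
\end{sublem}

\begin{proof}
We keep the notation of Sublemma~\ref{S:key}. Among all such $C'$, choose one
with $U$ as small as possible, and then with $u$ as short as possible. Its
function $f'$ is nonnegative, by Sublemma~\ref{S:apt}.

In fact $f'>0$ on $V_U\setminus\{0\}$. Otherwise $f'$ would vanish on a ray of
the fan. By \eqref{E:ray}, the subcell of $C'$ attached to this ray would again
have the vector~$h$. It would have no lower subcell either, contrary to the
choice of~$U$.

Suppose that $u$ is not a Garside generator, and let $\theta$ be the orthogonal
projection to $V_U$ of the root $\gamma$ of Sublemma~\ref{S:key}. Since
$(\gamma,h)=0$ and $[Q'_y]-h\in V_U$, we have
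\[
(\theta,[Q'_y]-h)=(\gamma,[Q'_y])\ge0\qquad\text{for all }y\in W_U.
\]
So $f'(-\theta)\le0$, whence $\theta=0$ and $(\gamma,[M(g)])=0$. Therefore
$M(g)\cong M(g')$, where $g'=u'^{-1}q$ and $u'$ is shorter than~$u$. By
Sublemma~\ref{S:summit}, the subcell $A_Ug'$ has summit~$g'$. It has the same
vector $h$ and the same function $f'$ as~$C'$. By Sublemma~\ref{S:apt} it has no
lower subcell, which contradicts the choice of~$u$.

Hence $u\in W_T$. As before, $u$ is the shortest element of $uW_U$, so
$Q_{uy}=uQ'_y$ for $y\in W_U$. Now $h$ is a convex combination of the $[Q'_y]$, and
$u$ fixes~$h$. So $h$ is a convex combination of the $[Q_{uy}]$, and $f\ge0$. We
conclude by Sublemma~\ref{S:apt}.
\end{proof}

\begin{proof}[Proof of Sublemma~\ref{S:low}]
Let $C$ have type~$T$, put $h=h(C)$, and let $P=\{j\in I:(h,\alpha_j)>0\}$. Then
$T\cup P$ is spherical. To see this, let $J$ be a connected component of the
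Coxeter graph on $T\cup P$ which meets~$P$, and let $h_J\in V_J$ be the
restriction of~$h$. We have $(h_J,\alpha_j)\ge(h,\alpha_j)\ge0$ for all $j\in J$,
and the last inequality is strict at least once. By Perron--Frobenius, the least
eigenvalue $\lambda$ of the Gram matrix of $J$ has an eigenvector $z$ with
positive coordinates. Then $\lambda\sum_{j\in J}z_jh_j=(h_J,z)>0$, so $\lambda>0$.

For spherical $T'\supseteq T$, write $C_{T'}$ for the cell of type $T'$
containing~$C$. By \eqref{E:compare}, the cell $C_{T'}$ can be lower than $C$ only
if $T'$ meets~$P$, and it is lower if $T\subsetneq T'\subseteq T\cup P$.

(a) Suppose $P\ne\emptyset$. Every lower subcell is adjacent to the lower cell
$C_{T\cup P}$. Every lower supercell $C_{T'}$ is joined to $C_{T\cup P}$ through
$C_{T\cup(T'\cap P)}$. If $P=\emptyset$, then $\Low(C)$ consists of subcells, and
Sublemma~\ref{S:apt} applies.

(b) By symmetry we may assume that $C'$ is a subcell of $C$, of type~$U$. Put
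$h'=h(C')$. If $(h',\alpha_j)>0$ for some $j\in T\setminus U$, then the supercell
of $C'$ of type $U\cup\{j\}$ lies in both $\Low(C)$ and $\Low(C')$. Otherwise
\eqref{E:compare} forces all these numbers to vanish, so $h'=h$.

If now $P\neq\emptyset$, then $C_{T\cup P}$ lies in both sets. If $P=\emptyset$,
both sets consist of subcells, so $\Low(C')\subseteq\Low(C)$. In this case
Sublemma~\ref{S:tie} shows that $\Low(C)$ is empty whenever $\Low(C')$ is.
\end{proof}

This finishes the proof of Lemma~\ref{L:conn}, and with it the proof of
Theorem~\ref{T:main}.

\section{What do the labels of a general element measure?}

For elements which are not fractions, the Garside length is not even bounded
by a function of the extreme labels.

\begin{example}\label{X:free}
Let $I=\{1,2,3\}$ and $m_{ij}=\infty$ for $i\ne j$, so that $A$ is free. Put
$i_k\equiv k \pmod 3$ and $\varepsilon_k=(-1)^{k-1}$, and let
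\[
\beta_n=\sigma_{i_1}^{\varepsilon_1}\cdots\sigma_{i_n}^{\varepsilon_n}
=\sigma_1\sigma_2^{-1}\sigma_3\sigma_1^{-1}\sigma_2\sigma_3^{-1}\cdots .
\]
Free reduction never increases the number of sign changes in a word, so
$\ell(\beta_n)=n$. We claim that all labels of $\beta_n$ lie in $[-1,1]$.

The roots $\gamma_k=s_{i_1}\cdots s_{i_{k-1}}\alpha_{i_k}$ satisfy
$\gamma_{k+3}=2\gamma_{k+2}+2\gamma_{k+1}-\gamma_k$, and the first three form a
basis of~$V$. The signs $\varepsilon_k$ satisfy the same recursion. So there is a
linear form $\varphi$ with $\varphi(\gamma_k)=\varepsilon_k$ for all~$k$. Let
$\mathcal T\subseteq\cH$ consist of the objects with $\varphi>0$ on all nonzero
quotients, and let $\mathcal F$ consist of those with $\varphi\le0$ on all
subobjects. This is a torsion pair, so $\mathcal F$ and $\mathcal T[-1]$ generate
a heart $\cH'\subseteq\cD^{[0,1]}$ \cite{HRS}. We have $\varphi\le0$ on~$\cH'$.

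We show by induction that $\beta_n^{-1}\cH'\subseteq\cD^{[0,1]}$. Let $S$ be
simple of colour $i=i_{n+1}$, and let $Y\in\cH'$. By \eqref{E:tilt}, the object
$\beta_nS$ lies in $\cH'$ or in $\cH'[1]$, and the sign $\varepsilon_{n+1}$ of
$\varphi([\beta_nS])$ decides which. If $\varepsilon_{n+1}=1$, then
$\beta_nS\in\cH'[1]$. So $\Hom(\beta_nS,Y)=0$, and $H^0(\beta_n^{-1}Y)$ has no
$i$-socle. If $\varepsilon_{n+1}=-1$, then $\beta_nS\in\cH'$. So
$\Hom(Y,\beta_nS[-1])=0$, and $H^1(\beta_n^{-1}Y)$ has no $i$-top. In both cases
Lemma~\ref{L:letter} gives $\beta_{n+1}^{-1}Y\in\cD^{[0,1]}$. By \eqref{E:tilt}
again, $\beta_n^{-1}\cH\subseteq\cD^{[-1,1]}$, which proves the claim.
\end{example}

Let us call an element \emph{shallow} if its labels lie in $[-1,1]$. In spherical
type these are the elements $u^{-1}v$ with $u$ and $v$ Garside generators, that
is, the Mikado braids of~\cite{DG}. The example suggests that we enlarge the
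generating set, and then the labels do control the length of every element.

\begin{theorem}\label{T:all}
Let $A$ be any Artin group of finite rank, and suppose that the labels of
$\beta\in A$ lie in $[-a,b]$, where $a,b\ge1$. Then $\beta$ is a product of $b$
elements with labels in $[-a,1]$, and it is a product of $ab$ shallow elements.

In particular, if $LL(\beta)\ge1$, then $LL(\beta)$ is the least number of
elements with $LL\le1$ whose product is~$\beta$.
\end{theorem}

This will follow from an interpolation property. First we make an observation.
Let $X$ and $Y$ be multidiagrams with $gX\in\cD^{\le k}$ and $gY\in\cD^{\ge l}$,
and suppose that $\Hom(X[k-l],Y)=0$. Then
\begin{equation}\label{E:orth}
\text{if $H^k(gX)$ has an $i$-top, then $H^l(gY)$ has no $i$-socle.}
\end{equation}
Indeed, suppose that $P_i(c)$ is a simple quotient of the first layer and
$P_i(c')$ a simple subobject of the second. Choose $e\in\cC$ such that $c'$ is a
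summand of $c\otimes e$. By (F4), $P_i(c')$ is a quotient of
$H^k(g(X\otimes e))$, and $X\otimes e$ is a summand of a sum of copies of~$X$.
Hence $\Hom(X[k-l],Y)=\Hom(H^k(gX),H^l(gY))$ is nonzero, a contradiction.

\begin{lemma}\label{L:inter}
Let $X$ and $Y$ be multidiagrams with $\Hom(X[n],Y)=0$ for all $n\ge1$. If the
sets $R_0=\{g:gX\in\cD^{\le0}\}$ and $R'=\{g:gY\in\cD^{\ge0}\}$ are both
nonempty, then they intersect.
\end{lemma}

\begin{proof}
We use the heights defined by~$X$. Let $C$ be a lowest cell which meets~$R'$; let
$T$ be its type and $b$ its level. Take $g\in C\cap R'$. If the highest nonzero
layer of $gX$ has degree $k>b$, then it is $T$-supported, so it has an $i$-top
with $i\in T$. By \eqref{E:orth} and Lemma~\ref{L:letter}(b), we have
$\sigma_i^{-1}g\in R'$. We replace $g$ by this element and repeat. For each~$k$
the letters used form a reduced word in~$W_T$, by Lemma~\ref{L:gen}(b). So after
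finitely many steps we reach an element of $C\cap R_b\cap R'$. If $b=0$ we are
done.

Suppose $b\ge1$. Since $R'$ is stable under left multiplication by~$A^+$, the
summit $q$ of $C$ lies in~$R'$. By Sublemma~\ref{S:summit} and \eqref{E:orth},
the layer $B=H^0(qY)$ has no nonzero $T$-supported subobject. For $w\in W_T$,
\eqref{E:KQ} then gives $H^{-1}(w^{-1}qY)=H^{-1}(w^{-1}B)=0$, so $w^{-1}q\in R'$.
Thus every cell in the apartment of $C$ meets~$R'$, and so does every supercell
of~$C$. By \eqref{E:descent} and Sublemma~\ref{S:apt}, one of these cells is lower
than~$C$. This contradicts the choice of~$C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:all}]
Assume $b\ge2$, and put
\[
X=G[b-1]\oplus\beta^{-1}G[a],\qquad Y=G[-a]\oplus\beta^{-1}G[-1].
\]
The condition $gX\in\cD^{\le0}$ says that $LL(g)\le b-1$ and
$SL(\beta g^{-1})\ge-a$. It holds for $g=1$. The condition $gY\in\cD^{\ge0}$ says
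that $SL(g)\ge-a$ and $LL(\beta g^{-1})\le1$. It holds for $g=\beta$.

For $n\ge1$, the space $\Hom(X[n],Y)$ has four summands. Two of them are spaces
of maps of negative degree from $G$ to itself. The other two are
$\Hom(\beta G[b+n],G)$ and $\Hom(\beta^{-1}G[a+n],G[-a])$. In each case the source
lies in $\cD^{\le-1}$ and the target in $\cD^{\ge0}$, so all four vanish.

By Lemma~\ref{L:inter}, some $g$ satisfies both conditions. Then
$\beta=(\beta g^{-1})g$, where the two factors have labels in $[-a,1]$ and in
$[-a,b-1]$. Induction on $b$ gives the first assertion. Applying it to the
inverses of the $b$ factors splits each of them into $a$ shallow elements. The
last assertion follows from the first and the subadditivity of~$LL$.
\end{proof}

Shallow elements are close relatives of the Garside generators: they differ from
them only in the signs of their letters.

\begin{prop}\label{P:shallow}
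Let $\beta$ be shallow, and let $s_{i_1}\cdots s_{i_r}$ be any reduced word for
its image in~$W$. Then $\beta=\sigma_{i_1}^{\pm1}\cdots\sigma_{i_r}^{\pm1}$ for
some choice of signs.
\end{prop}

\begin{proof}
Apply \eqref{E:orth} with $X=Y=G$, $k=1$ and $l=-1$. By Lemma~\ref{L:letter}, for
every $i$ at least one of $\sigma_i^{\pm1}\beta$ is shallow. So it suffices to
show that a shallow $\beta$ with trivial image in $W$ is trivial.

As in~\cite{O1}, enlarge $I$ by a colour $0$, with $m_{0i}=3$ and $\Pi_{0i}$ the
unit object for all $i\in I$. Let $P$ be the sum of the simple objects of
colour~$0$. For $Z$ in the original category, (F1) shows that
$\Hom^k(Z,P)\neq0$ if and only if $H^{1-k}(Z)\ne0$. So for $S$ simple with colour
in~$I$, the space $\Hom^k(S,\beta P)=\Hom^k(\beta^{-1}S,P)$ vanishes unless
$0\le k\le2$.

The layers of $\beta P$ in nonzero degrees are $I$-supported. A simple subobject
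of a lowest layer of negative degree would contradict this vanishing. By (F2),
so would a simple quotient of a highest layer of positive degree. Hence $\beta P$
lies in the heart. It has the same class and the same factors of colour $0$
as~$P$, so $\beta P\cong P$. Thus $\Hom^k(\beta^{-1}S,P)=0$ for $k\ne1$, and $0$ is
the only label of $\beta^{-1}$. By Theorem~\ref{T:main}(a), $\beta=1$.
\end{proof}

\section{Outlook}

If the extreme labels of $\beta$ are $-a$ and $b$, with $a,b\ge1$, then the number
of shallow factors needed to write $\beta$ lies between $\max(a,b)$ and $ab$.
These bounds agree when $a=1$ or $b=1$. In general the upper bound cannot be
lowered below $a+b-1$. Indeed, in a free group the reduced word of a shallow
element never has two equal consecutive letters, by
Proposition~\ref{P:shallow}, so $\sigma_1^b\sigma_2^{-a}$ needs $a+b-1$ factors.
We have not been able to close this gap.

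\begin{question}
Is every element with labels in $[-a,b]$, where $a,b\ge1$, a product of $a+b-1$
shallow elements?
\end{question}

Example~\ref{X:free} rules out a formula in terms of the two extreme labels, but
the diagram contains much more information than these.

\begin{question}
Can the Garside length of an element which is not a fraction be computed from
its whole diagram? For which Artin groups does \eqref{E:formula} give the length
of every element?
\end{question}

\begin{question}
Does Theorem~\ref{T:main} have an analogue for dual Artin monoids of
non-spherical type, extending the results of \cite{IW} and~\cite{LQ}?
\end{question}

\end{document}
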